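\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Cycles of the minimum 2-factor]
{Poisson-Dirichlet asymptotics for the\\ minimum 2-factor with random costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimum 2-factor, random travelling salesman problem,
Poisson-Dirichlet distribution, split-merge dynamics, switchings}

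\begin{abstract}
We study the cheapest 2-factor of the complete graph on $n$ vertices with
independent edge costs, a basic relaxation of the random symmetric travelling
salesman problem. In contrast to the directed case, its cycle structure is not
determined by symmetry. We prove that it has $(\frac12+o(1))\log n$ cycles,
improving Frieze's bound $O(n/\log n)$, and that the rescaled cycle lengths
converge to the Poisson-Dirichlet distribution with parameter $\frac12$. Both
results hold in every pseudo-dimension. The proof finds a positive density of
edges at which cycles can be split and merged without destroying optimality,
and shows that these edges are evenly spread along the cycles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

\subsection{Mathematical setting and motivation}

We work in the mean-field model of combinatorial optimisation. The edges of the
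complete graph on $V=\{1,\dots,n\}$ carry independent non-negative costs with a
common distribution function $G$. A \emph{2-factor} is a set of edges meeting
every vertex exactly twice, that is, a partition of $V$ into cycles of length at
least three. We write $F_n$ for the 2-factor of least total cost. A travelling
salesman tour is a 2-factor with a single cycle, so $F_n$ solves a relaxation of
the symmetric travelling salesman problem, and its cycles are the subtours that
have to be joined to obtain a tour.

Let $N_k$ be the number of cycles of length $k$ in $F_n$ and let $N=\sum_kN_k$.
If $\ell_1\ge\ell_2\ge\dots\ge\ell_N$ are the cycle lengths, we set
\[
p^{(n)}:=\frac1n(\ell_1,\dots,\ell_N,0,0,\dots)\,.
\]
Our aim is to determine the behaviour of $N$ and $p^{(n)}$ as $n\to\infty$.

For directed costs the answer is classical. The relaxation is then the
assignment problem, whose solution is a uniform permutation because the columns
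of the cost matrix are exchangeable. It therefore has about $\log n$ cycles.
This fact underlies Karp's patching algorithm \cite{Ka79} and the estimates of
Frieze and Sorkin \cite{FS07} for the asymmetric travelling salesman problem.

For undirected costs only the vertices are exchangeable. This makes $F_n$
uniform given its cycle lengths, but says nothing about the lengths themselves.
Frieze \cite{Fr04} proved that for uniform costs $N=O(n/\log n)$ with high
probability, and used this to show that the optimal tour and the optimal
2-factor have asymptotically the same cost. The limiting cost, studied in the
physics literature since \cite{MP86}, was established by W\"astlund
\cite{Wa10,Wa09}. These results do not decide whether $F_n$ has logarithmically
many cycles, or even whether it has a cycle of length proportional to $n$, and
we know of no improvement of Frieze's bound in the literature. Much more is
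known for 2-factors chosen uniformly at random, in the complete graph
\cite{ABT03} and recently in random regular graphs \cite{AH26}, where counting
is available. The probability that a given 2-factor is optimal is instead the
measure of a cone cut out by exponentially many inequalities, and no formula for
it is known.

\subsection{Main results}

We assume throughout that
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $G$ is continuous;
\item\label{A2} there are $d>0$ and $a_1,a_2,x_0>0$ such that
$a_1x^d\le G(x)\le a_2x^d$ for $0\le x\le x_0$.
\end{enumerate}
By \ref{A1} the minimiser $F_n$ is almost surely unique. The exponent $d$ is
called the \emph{pseudo-dimension}. Uniform and exponential costs have $d=1$.
Our first result describes the long cycles.

\begin{theorem}\label{thm:PD}
Under \ref{A1} and \ref{A2}, the sequence $p^{(n)}$ converges in distribution,
in $\ell^1$, to the Poisson-Dirichlet law $\PD(\frac12)$.
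\end{theorem}

The second result counts cycles on all scales.

\begin{theorem}\label{thm:count}
Under \ref{A1} and \ref{A2}, there are constants $c,C>0$ such that for all
sufficiently large $n$
\begin{equation}\label{eq:Nk}
\frac ck\le\E N_k\le\frac Ck\qquad\text{for all }3\le k\le n/2\,.
\end{equation}
Moreover,
\[
\frac N{\log n}\longrightarrow\frac12\qquad\text{in probability and in }L^1\,.
\]
\end{theorem}

\begin{remark}
Both limits are independent of $G$ and agree with those for a uniformly chosen
2-factor. They concern the exact integer optimum, without any perturbation of
the costs. The proofs use neither the cavity method nor the existence of a
limiting cost.
\end{remark}

\subsection{Key steps of the proofs}

Replacing two edges $ab,a'b'$ of a 2-factor by $aa',bb'$ merges two cycles,
splits a cycle, or reverses an arc. If we move the two costs along with the
edges, the law of the costs is preserved, but optimality may be lost. We call an
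edge of $F_n$ \emph{strong} if it is cheap and all unused edges at its endpoints
are expensive. The first step is to show that a switch of two strong edges
almost always preserves optimality. Hence the law of $F_n$ is approximately
reversible for split-merge moves performed at strong edges.

This is useful only if we know where the strong edges are. An arbitrary pair of
edges can be made strong, and then switched, at the price of a bounded factor in
probability. This cruder comparison gives the upper bound in \eqref{eq:Nk}. It
also allows us to make two distant arcs adjacent. Adjacent long arcs contain
nearly the same proportion of strong edges by stationarity, and it follows that
distant arcs do too. Sampling strong edges is then equivalent to sampling
uniform edges, and reversibility identifies both limits.

Several ingredients have precedents. Split-merge dynamics were used to prove a
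Poisson-Dirichlet limit by Schramm \cite{Sc05}. Chleboun, Gabriel and
Grosskinsky \cite{CGG21} obtain such a limit from approximate reversibility,
checked by comparing weights before and after a merge, and we use this technique
here. Switchings were applied to cycle types by Cavenagh, Greenhill and Wanless
\cite{CGW08}, and to the connection pattern of sampled edges by Arratia,
Canfield and Hales \cite{ACH23}. Our equidistribution step is a finite form of
the surgery arguments for indistinguishability in \cite{LS99,Qu99}. Conditioning
on the optimal solution goes back to Dyer, Frieze and McDiarmid \cite{DFM86},
and Lemma \ref{lem:levels} adapts the alternating path expansion arguments of
\cite{Fr04,FS07}.

Section \ref{sec:back} collects definitions and states the a priori estimates.
Theorems \ref{thm:PD} and \ref{thm:count} are proved in Sections \ref{sec:PD}
and \ref{sec:count}, and Section \ref{sec:concl} lists consequences and open
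questions. The a priori estimates are proved in Appendix \ref{sec:app}.

\section{Background on partitions and 2-factors}\label{sec:back}

Constants $c,C>0$ depend only on $G$, unless a subscript indicates otherwise,
and may change from line to line. We always take $n$ large in terms of the fixed
parameters. The threshold for $n$ never depends on a 2-factor or a cycle length.

\subsection{The Poisson-Dirichlet distribution}\label{sec:PDback}

The law $\PD(\theta)$ is that of the decreasing rearrangement of
$B_1,(1-B_1)B_2,(1-B_1)(1-B_2)B_3,\dots$, where the $B_i$ are independent
$\mathrm{Beta}(1,\theta)$ variables. Its entries sum to one, and a size-biased
entry has the law of $B_1$.

Given a random decreasing probability vector $p$, draw $m$ indices independently
from $p$ and partition $\{1,\dots,m\}$ according to equal outcomes. We use
Kingman's continuity theorem together with the Ewens sampling formula, see
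\cite{Ki78} and \cite[Chapters 2 and 3]{Pi06}: a sequence of such vectors
converges in law to $\PD(\theta)$, coordinatewise, if and only if for every $m$
the probability of each set partition with block sizes $m_1,\dots,m_r$ converges
to
\begin{equation}\label{eq:ewens}
\frac{\theta^r\prod_{j=1}^r(m_j-1)!}{\theta(\theta+1)\cdots(\theta+m-1)}\,.
\end{equation}
Since the limit has mass one, the convergence then holds in $\ell^1$ by
Scheff\'e's lemma.

An \emph{arrow} of a 2-factor $F$ is an ordered pair $e=(a,b)$ with $ab\in F$.
We write $-e=(b,a)$, and $e+i$ for the arrow reached after $i\in\mathbb Z$ steps
along the cycle in the direction of $e$. Both operations permute the $2n$
arrows. A function of edges is evaluated at an arrow by forgetting its
direction.

Let $e_1,\dots,e_m$ be arrows on distinct edges, and label the tail and the head
of $e_i$ by $2i-1$ and $2i$. Deleting these edges cuts the cycles containing
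them into $m$ paths, which may be single vertices. Pairing the two labels at the
ends of each path gives a perfect matching $\Pi_m$ of $\{1,\dots,2m\}$. If the
edges are not distinct, $\Pi_m$ is undefined.

\begin{lemma}\label{lem:kingman}
Let $e_1,\dots,e_m$ be independent uniform arrows of $F_n$. If for every
$m\ge2$ the law of $\Pi_m$ converges to the uniform law on perfect matchings,
then $p^{(n)}$ converges in law to $\PD(\frac12)$.
\end{lemma}

\begin{proof}
Two of the arrows lie on the same cycle of $F_n$ exactly when their labels lie
in the same component of the union of $\Pi_m$ with the pairs $\{2i-1,2i\}$. A
given set partition with block sizes $m_1,\dots,m_r$ arises from
$\prod_j2^{m_j-1}(m_j-1)!$ of the $(2m-1)!!$ matchings. The ratio of these
numbers is \eqref{eq:ewens} with $\theta=\frac12$.
\end{proof}

\subsection{Alternating trails}

We generate the costs from independent \emph{levels} $\xi_f$, uniform on
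$(0,n)$. After multiplication by $n^{1/d}$, which does not affect $F_n$, the
cost of the edge $f$ is $h(\xi_f)$, where $h(x):=n^{1/d}G^{-1}(x/n)$ and
$G^{-1}$ is the quantile function. The function $h$ is strictly increasing, and
by \ref{A2}
\begin{equation}\label{eq:h}
h(x)\ge cx^{1/d}\quad(0<x<n),\qquad h(x)\le Cx^{1/d}\quad(0<x\le\sqrt n)\,.
\end{equation}
For a 2-factor $F$, let $U_F$ be the set of level vectors for which $F$ is
optimal. We write $\P_F=\P(\,\cdot\mid U_F)$, with expectation $\E_F$.

Relative to $F$, an edge is \emph{inner} if it belongs to $F$ and \emph{outer}
otherwise. The event $U_F$ is increasing in the levels of the outer edges. An
\emph{alternating trail} is a walk without repeated edges that uses inner and
outer edges in turn. Its \emph{gain} is the cost of its inner edges minus the
cost of its outer edges. A closed alternating trail of even length is an
\emph{alternating circuit}. Exchanging inner and outer edges along a circuit
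gives another 2-factor. Conversely, the symmetric difference of $F$ with any
2-factor decomposes into alternating circuits, by pairing its inner and outer
edges at each vertex. Hence $F$ is optimal if and only if no alternating circuit
has positive gain.

For vertices $u,v$, possibly equal, and a set $A$ of outer edges, consider the
alternating trails from $u$ to $v$ that avoid $A$ and begin and end with an
inner edge. Let $g^A_{uv}$ be the maximum of zero and their gains. By
\eqref{eq:h} we can fix a constant $\kappa$ such that, for all $g\ge0$,
\begin{equation}\label{eq:kappa}
h(x)\le g+h(1)\quad\Longrightarrow\quad x\le\kappa(1+g)^d\,.
\end{equation}
Put $\zeta^A_{uv}:=\kappa(1+g^A_{uv})^d$, omit $A$ when it is empty, and define
\[
T_L:=\frac1{n^2}\sum_{u,v\in V}\zeta_{uv}^2\,\one\{\zeta_{uv}\ge L\}\,.
\]
For fixed $F$ all these quantities are non-increasing in the outer levels. Also
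$\zeta^A_{uv}\le\zeta_{uv}$, and $\zeta^A_{uv}$ does not depend on the levels in
$A$. When no 2-factor is specified, we mean $F_n$.

\begin{proposition}[A priori estimates]\label{prop:apriori}
There are a function $\psi(x)=C\exp(-cx^{1/(d+1)})$, a sequence
$W_n=C(\log n)^{1+2/d}$, a constant $L_0\ge1$ and an event $\cG$ with
$\P(\cG^c)\le n^{-40}$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item On $\cG$, for every $x\ge0$, at most $n\psi(x)$ edges of $F_n$ have level
at least $x$.
\item On $\cG$, every alternating trail has gain at most $W_n$.
\item Call $F$ \emph{typical} if $\P_F(\cG^c)\le n^{-20}$, and let
$\cA_L:=\cG\cap\{T_L\le1/L\}$. For fixed $L\ge L_0$ and large $n$, every typical
$F$ satisfies $\P_F(\cA_L^c)\le1/L$.
\end{enumerate}
\end{proposition}

By Markov's inequality, $F_n$ is typical with probability at least $1-n^{-20}$.
By (i), a uniform arrow $e$ of $F_n$ satisfies
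\begin{equation}\label{eq:fourth}
\E\,\xi_e^4\le C\,.
\end{equation}

\subsection{Switches}\label{sec:switch}

A \emph{switch} of $F$ is a quadruple $q=(a,b,a',b')$ of distinct vertices with
$ab,a'b'\in F$ and $aa',bb'\notin F$. We identify it with the pair of arrows
$e=(a,b)$, $e'=(a',b')$. The four vertices are its \emph{ports}, and the outer
edges meeting a port are its \emph{exits}. There are at most $4n$ exits, among
them $aa'$ and $bb'$. Set
\[
F^q:=\big(F\setminus\{ab,a'b'\}\big)\cup\{aa',bb'\},\qquad q^*:=(a,a',b,b')\,.
\]
Then $q^*$ is a switch of $F^q$, and $(F,q)\mapsto(F^q,q^*)$ is an involution.

Let $\cQ_k(F)$ be the set of pairs $(e,e')$ with $e$ on a cycle of length $k$
and $e'$ on another cycle. Each such pair is a switch that merges the two
cycles, and
\begin{equation}\label{eq:Qk}
|\cQ_k(F)|=4k(n-k)N_k(F)\,.
\end{equation}
In $F^q$ the arrow $\tilde e:=(b',b)$ is followed by $e+1,\dots,e+(k-1)$ and
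then by $\tilde e+k=(a,a')$. So for fixed $k\ge3$ the map
\begin{equation}\label{eq:bij}
(F,q)\longmapsto(F^q,\tilde e),\qquad q\in\cQ_k(F),
\end{equation}
is a bijection onto the pairs consisting of a 2-factor and an arrow on one of
its cycles of length at least $k+3$.

\section{Proof of Theorem \ref{thm:PD}}\label{sec:PD}

We first prove approximate reversibility at strong edges. We then compare
2-factors that differ by a general switch, and finally use this comparison to
show that strong edges are equidistributed.

\subsection{Approximate reversibility}

Fix $L\ge L_0$. An edge $f\in F$ is \emph{strong} if $\xi_f\le1$ and every outer
edge meeting $f$ has level at least $L$. Let $S(F,\xi)$ be the set of strong
edges and $S_n:=S(F_n,\xi)$.

Consider triples $(F,S,q)$, where $S\subset F$ and $q=(a,b,a',b')$ is a switch
of $F$ with $ab,a'b'\in S$. Let $S^q$ be obtained from $S$ by replacing these
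two edges by $aa',bb'$. For a function $\varphi$ of such triples put
$\varphi^*(F,S,q):=\varphi(F^q,S^q,q^*)$ and
\[
\Sigma\varphi:=\sum_q\varphi(F_n,S_n,q),
\]
where the sum runs over the switches of $F_n$ with both edges in $S_n$.

\begin{proposition}\label{prop:rev}
For large $n$ and every $\varphi\ge0$,
\[
\big|\E\,\Sigma\varphi-\E\,\Sigma\varphi^*\big|\le
\E\Big[\Big(\one_{\cA_L^c}+\frac{17}L\Big)
\big(\Sigma\varphi+\Sigma\varphi^*\big)\Big]\,.
\]
\end{proposition}

The proof rests on a sufficient condition for a switch to preserve optimality.

\begin{definition}
A switch $q=(a,b,a',b')$ of $F$ is \emph{$R$-safe} for the levels $\xi$ if
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} every alternating trail has gain at most $W_n$;
\item\label{S2} $\xi_{aa'}>\sqrt n$ and $\xi_{bb'}>\sqrt n$;
\item\label{S3} there are no two distinct exits $f=xu$ and $f'=yv$, with $x,y$
ports, such that $\max\{\xi_f,\xi_{f'},R\}\le\zeta_{uv}^{\{f,f'\}}$.
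\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:crit}
Let $R\ge1$ and $\xi\in U_F$, and let $q$ be $R$-safe. Suppose that $\xi'$
satisfies
\[
\xi'_{aa'}\le1,\qquad\xi'_{bb'}\le1,\qquad
\xi'_{ab}=\xi_{aa'},\qquad\xi'_{a'b'}=\xi_{bb'},
\]
that $\xi'_f\ge\max\{\xi_f,R\}$ for all exits $f$ other than $aa',bb'$, and that
$\xi'=\xi$ on the remaining edges. Then $\xi'\in U_{F^q}$.
\end{lemma}

\begin{lemma}\label{lem:safe}
Let $R\ge L_0$, let $q$ be a switch of $F$, and let $B\subset U_F$ be an event
that is increasing in the levels of the exits of $q$. Then
\[
\P\big(B\cap\cA_R\cap\{q\text{ is not $R$-safe}\}\big)\le\frac{17}R\,\P(B)\,.
\]
In particular, $\P_F(q\text{ is not $R$-safe})\le18/R$ for typical $F$.
\end{lemma}

We first deduce the proposition and then prove the two lemmas.

\begin{proof}[Proof of Proposition \ref{prop:rev}]
Fix a triple $(F,S,q)$ and let $B:=U_F\cap\{S(F,\xi)=S\}$. Put
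\[
\mu(F,S):=\P(B),\qquad\nu(F,S):=\P(B\cap\cA_L^c)+\frac{17}L\P(B)\,.
\]
On $B$ all exits have level at least $L$, so raising their levels does not
change the set of strong edges. Thus $B$ is increasing in these levels. By Lemma
\ref{lem:safe}, the part of $B$ on which $q$ is $L$-safe has probability at
least $\mu(F,S)-\nu(F,S)$.

Exchange the coordinates $\xi_{ab}\leftrightarrow\xi_{aa'}$ and
$\xi_{a'b'}\leftrightarrow\xi_{bb'}$. This preserves $\P$, and by Lemma
\ref{lem:crit} it maps that part of $B$ into $U_{F^q}$. Afterwards all outer
edges at the ports still have level at least $L$, so the new set of strong edges
is $S^q$. Hence $\mu(F,S)-\nu(F,S)\le\mu(F^q,S^q)$. Applying this to
$(F^q,S^q,q^*)$ as well gives
\[
|\mu(F,S)-\mu(F^q,S^q)|\le\nu(F,S)+\nu(F^q,S^q)\,.
\]
Multiply by $\varphi(F,S,q)$ and sum over all triples. The claim follows because
$(F,S,q)\mapsto(F^q,S^q,q^*)$ is an involution.
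\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crit}]
Let $Z$ be an alternating circuit for $F^q$. We show that its gain under $\xi'$
is not positive. Call $ab,a'b',aa',bb'$ \emph{special}. A part of $Z$ without
special edges is also alternating for $F$, and its gain under $\xi'$ is at most
its gain under $\xi$. Since $\xi\in U_F$, we are done if $Z$ has no special
edge.

Suppose that $Z$ contains $ab$ or $a'b'$. Removing the special edges leaves at
most four trails. By \ref{S1} and \ref{S2}, the gain of $Z$ is at most
$4W_n+2h(1)-h(\sqrt n)$, which is negative for large $n$.

Otherwise $Z$ contains $j\in\{1,2\}$ of the edges $aa',bb'$ and no other special
edge. These contribute at most $jh(1)$ to the gain. Removing them leaves $j$
non-empty trails between ports, each beginning and ending with an exit. It
suffices to show that each has gain at most $-h(1)$. For a single exit this
follows from $R\ge1$. A longer trail consists of an exit $f=xu$, a trail from
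$u$ to $v$ that avoids $f,f'$ and begins and ends with an inner edge, and an
exit $f'=vy$. If its gain exceeded $-h(1)$, then
\[
h(\xi'_f)+h(\xi'_{f'})\le g^{\{f,f'\}}_{uv}+h(1),
\]
where the right-hand side refers to $(F,\xi)$. By \eqref{eq:kappa}, both
$\xi'_f$ and $\xi'_{f'}$ would be at most $\zeta^{\{f,f'\}}_{uv}$, which
contradicts \ref{S3}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:safe}]
We use Harris' inequality \cite{Ha60}: under a product measure, an increasing
and a decreasing event are negatively correlated. Condition \ref{S1} holds
almost surely on $B\cap\cA_R$. The part of $B$ on which \ref{S2} fails has
probability at most $2n^{-1/2}\P(B)\le\P(B)/R$.

For \ref{S3}, let $B':=B\cap\{T_R\le1/R\}$, with $T_R$ computed relative to $F$.
This event is increasing in the levels of the exits. Fix distinct exits $f=xu$
and $f'=yv$ and condition on all other levels, which determines
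$z:=\zeta^{\{f,f'\}}_{uv}$. Harris' inequality in the two remaining coordinates
gives
\begin{align*}
\P\big(B'\cap\{\max\{\xi_f,\xi_{f'},R\}\le z\}\big)
&\le n^{-2}\,\E\big[z^2\one\{z\ge R\};B'\big]\\
&\le n^{-2}\,\E\big[\zeta_{uv}^2\one\{\zeta_{uv}\ge R\};B'\big]\,.
\end{align*}
The sum over $u,v$ and the $16$ choices of $x,y$ is at most
$16\,\E[T_R;B']\le16\,\P(B)/R$. The last assertion follows by taking $B=U_F$ and
using Proposition \ref{prop:apriori}(iii).
\end{proof}

\subsection{Comparison under general switches}

Let $R\ge L_0$ be a second parameter. Strong edges are still defined in terms of
$L$. We write
\[
\eps_R:=19/R+2\psi(R),
\]
which tends to zero as $R\to\infty$. Let $q$ be a switch of $F$ and let $M\ge1$
be a function of the levels in $F\cap F^q$. Define $\xi'=\Theta\xi$ by
\[
\xi'_{aa'}=\xi_{ab}/M,\qquad\xi'_{bb'}=\xi_{a'b'}/M,\qquad
\xi'_{ab}=\xi_{aa'},\qquad\xi'_{a'b'}=\xi_{bb'},
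\]
by $\xi'_f=R+(1-R/n)\xi_f$ for the exits other than $aa',bb'$, and by
$\xi'=\xi$ elsewhere.

\begin{lemma}\label{lem:dom}
Let $D:=U_F\cap\{q\text{ is $R$-safe},\ \xi_{ab}\le M,\ \xi_{a'b'}\le M\}$.
Then for every function $H\ge0$ of the levels,
\begin{equation}\label{eq:dom}
\E[H(\Theta\xi);D]\le e^{5R}\,\E[M^2H(\xi);U_{F^q}]\,.
\end{equation}
Moreover, the size $\Delta_q$ of the symmetric difference of $S(F,\xi)$ and
$S(F^q,\Theta\xi)$ satisfies
\begin{equation}\label{eq:Delta}
\E_F\Delta_q\le8(1+L)\,.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lem:crit} shows that $\Theta(D)\subset U_{F^q}$. For fixed levels in
$F\cap F^q$, the map $\Theta$ is affine and injective in the other coordinates,
with Jacobian at least $M^{-2}(1-R/n)^{4n}\ge M^{-2}e^{-5R}$ in absolute value.
A change of variables gives \eqref{eq:dom}.

At most $8$ edges of $F\cup F^q$ meet a port. Any other edge can change its
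status only if it meets an exit $f$ with $\xi_f<L$, and each such exit accounts
for at most two of these edges. By Harris' inequality $\P_F(\xi_f<L)\le L/n$ for
each of the at most $4n$ exits, and \eqref{eq:Delta} follows.
\end{proof}

We apply this to merges. A short cycle might consist of expensive edges only, so
we cut the cheaper of two consecutive edges and let the other one pay for the
Jacobian. For $q=(e,e')\in\cQ_k(F)$ we take $M=\max\{R,\xi_{e+1}\}$. We call $q$
\emph{obstructed} if it is not $R$-safe or $\xi_{e'}>R$. We call it
\emph{admissible} if it is not obstructed and $\xi_e<\xi_{e+1}$.

Each pair of consecutive edges gives, almost surely, exactly one arrow with
$\xi_e<\xi_{e+1}$. Hence this inequality holds for exactly half of the
$4k(n-k)$ switches in $\cQ_k(F)$ whose first arrow lies on a given $k$-cycle.

\begin{lemma}\label{lem:merge}
Let $3\le k\le n/2$.
\begin{enumerate}[label=(\alph*)]
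\item For typical $F$, the $\P_F$-expected number of obstructed switches in
$\cQ_k(F)$ is at most $\eps_R|\cQ_k(F)|$.
\item Let $H\ge0$ be a function of a 2-factor, one of its arrows and the levels.
If $e_0$ is a uniform arrow of $F_n$, then
\[
\E\sum_{q\in\cQ_k(F_n)\text{ admissible}}H(F_n^q,\tilde e,\Theta\xi)
\le C_R\,n\,\big(\E\,H(F_n,e_0,\xi)^2\big)^{1/2}\,.
\]
\item $\E N_k\le C/k$ and $\E N^2\le C\log^2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $e$, there are $2(n-k)\ge n$ choices of $e'$, and on $\cG$ at most
$2n\psi(R)$ of them have level above $R$. Now use Lemma \ref{lem:safe} and
$\P_F(\cG^c)\le1/R$.

(b) Sum \eqref{eq:dom} over $F$ and $q\in\cQ_k(F)$. The map \eqref{eq:bij} is
injective, and the arrow $e+1$ of $F$ is the arrow $\tilde e+1$ of $F^q$. So the
left-hand side is at most
\[
2n\,e^{5R}\,\E\big[(R+\xi_{e_0+1})^2H(F_n,e_0,\xi)\big]\,.
\]
Conclude by the Cauchy-Schwarz inequality and \eqref{eq:fourth}.

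(c) Fix $R$ with $\eps_R\le\frac14$. For typical $F$, part (a) and \eqref{eq:Qk}
show that the $\P_F$-expected number of admissible switches is at least
$\frac14|\cQ_k(F)|\ge\frac12knN_k(F)$. Apply (b) with $H=1$, and then with $H$
equal to the number of cycles plus one, noting that $N(F^q)+1=N(F)$. This gives
\[
\E N_k\le\frac Ck,\qquad
\E[N_kN]\le\frac Ck\big(\E(N+1)^2\big)^{1/2},
\]
since atypical 2-factors contribute at most $n^{-18}$ to either left-hand side.
At most one cycle is longer than $n/2$. Summing over $k$ therefore yields
$\E[N(N-1)]\le C\log n\,(\E(N+1)^2)^{1/2}$, which implies the second bound.
\end{proof}

\subsection{Equidistribution and identification of the limit}

Let $s(e)$ be the indicator that the arrow $e$ lies on a strong edge. The
proportions of strong edges in the whole 2-factor and on an arc are
\[
X:=\frac{|S|}n,\qquad X_k(e):=\frac1k\sum_{i=1}^ks(e+i)\,.
\]
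These are functions of $(F,\xi)$, evaluated at $(F_n,\xi)$ unless stated
otherwise. The average of $X_k(e)$ over all arrows $e$ equals $X$.

\begin{proposition}\label{prop:equi}
Fix $L\ge L_0$ and let $e$ be a uniform arrow of $F_n$. Then
\begin{gather}
\eta_L(x):=\limsup_{n\to\infty}\P(X<x)\longrightarrow0
\qquad\text{as }x\downarrow0,\label{eq:pos}\\
\lim_{k_0\to\infty}\limsup_{n\to\infty}\,\sup_{k\ge k_0}\E|X_k(e)-X|=0\,.
\label{eq:lln}
\end{gather}
\end{proposition}

\begin{proof}
Let $R\ge L$, and let $e=(a,b)$ and $e'=(a',b')$ be independent uniform arrows
of $F_n$. Let $D$ be the event that they form an $R$-safe switch $q$ and that
both have level at most $R$. They form a switch with probability $1-O(1/n)$, so
Lemma \ref{lem:safe} and Proposition \ref{prop:apriori}(i) give
$\P(D^c)\le\eps_R$. Write $\hat e=(a,a')$ for the first arrow of $q^*$. We sum
\eqref{eq:dom}, with $M=R$, over all $(F,q)$ and use that
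$(F,q)\mapsto(F^q,q^*)$ is injective. For every $H\ge0$ this gives
\begin{equation}\label{eq:annealed}
\E[H(F_n^q,\hat e,\Theta\xi);D]\le C_R\,\E\,H(F_n,e,\xi)\,.
\end{equation}

Take first $H=s(e)\one\{X<2x\}$, whose mean is at most $2x$. On $D$ the edge
$aa'$ is strong for $(F_n^q,\Theta\xi)$, because $R\ge L$. So the integrand on
the left of \eqref{eq:annealed} equals one on $D\cap\{X<x,\ \Delta_q\le xn\}$.
By \eqref{eq:Delta} we obtain $\eta_L(x)\le\eps_R+2C_Rx$. Letting $x\downarrow0$
and then $R\to\infty$ proves \eqref{eq:pos}.

Next fix $\ell$ and take $H=|X_\ell(e)-X_\ell(-e)|$. By Lemma
\ref{lem:merge}(c), a uniform arrow lies on a cycle of length at most $\ell$
with probability $O(\ell/n)$. So outside an event of probability $O(\ell/n)$,
the $\ell$ arrows following $-e$ and the $\ell$ arrows following $-e'$ avoid
$ab$ and $a'b'$. In $F_n^q$ these two arcs then follow $-\hat e$ and $\hat e$
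respectively, and therefore on $D$
\[
|X_\ell(-e)-X_\ell(-e')|\le H(F_n^q,\hat e,\Theta\xi)+2\Delta_q/\ell\,.
\]
Averaging $X_\ell(-e')$ over $e'$ gives $X$. Jensen's inequality,
\eqref{eq:annealed} and \eqref{eq:Delta} now yield
\begin{equation}\label{eq:glue}
\E|X_\ell(e)-X|\le\eps_R+C_R\,\E|X_\ell(e)-X_\ell(-e)|
+\frac{16(1+L)}\ell+O\Big(\frac\ell n\Big)\,.
\end{equation}

It remains to choose $\ell$. Let $v_\ell:=\E X_\ell(e)^2$. Since
$X_{2\ell}(e-\ell)$ is the mean of $X_\ell(e-\ell)$ and $X_\ell(e)$, and
$e-\ell$ is again uniform,
\[
\E\big(X_\ell(e)-X_\ell(e-\ell)\big)^2=4(v_\ell-v_{2\ell})\,.
\]
As $0\le v_\ell\le1$, for each $J$ and $n$ there is
$\ell\in\{2^J,2^{J+1},\dots,2^{2J-1}\}$ with $v_\ell-v_{2\ell}\le1/J$. Moreover
$|X_\ell(-e)-X_\ell(e-\ell)|\le1/\ell$. For this $\ell$, the expectation on the
right of \eqref{eq:glue} is at most $2J^{-1/2}+2^{-J}$.

For $k\ge8^J$, cutting the sum that defines $X_k(e)$ into blocks of length
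$\ell$ gives $\E|X_k(e)-X|\le\E|X_\ell(e)-X|+2^{-J}$. We obtain \eqref{eq:lln}
by letting $n$, then $J$, and finally $R$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PD}]
We verify the hypothesis of Lemma \ref{lem:kingman}. Fix $m\ge2$, $L\ge L_0$ and
$x>0$. For a perfect matching $\pi$ of $\{1,\dots,2m\}$ set
\[
Q_n(\pi):=\E\Big[\one\{X\ge x\}\,X^{-m}\prod_{i=1}^ms(e_i)\,
\one\{\Pi_m=\pi\}\Big]\,.
\]
Replacing each $e_i$ by $e_i+j_i$, where $1\le j_i\le k$, preserves the joint
law of the arrows. It also leaves $\Pi_m$ unchanged, unless two of the arrows
are within distance $2k$ along a cycle, which has probability $O_m(k/n)$. By
averaging over the $j_i$, we may therefore replace $s(e_i)$ by $X_k(e_i)$ in
$Q_n(\pi)$, with an error $O_m(x^{-m}k/n)$. Since
$|\prod_iX_k(e_i)-X^m|\le\sum_i|X_k(e_i)-X|$, it follows from \eqref{eq:lln}
that
\begin{equation}\label{eq:QP}
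\limsup_{n\to\infty}|Q_n(\pi)-\P(\Pi_m=\pi)|\le\eta_L(x)\,.
\end{equation}

Define $\varphi(F,S,q)$ as $\one\{X\ge x\}(2nX)^{-m}$ times the number of tuples
$(e_3,\dots,e_m)$ of arrows on $S$ for which $\Pi_m=\pi$ when $(e_1,e_2)=q$.
Then $\Sigma\varphi\le1$ and $\E\,\Sigma\varphi=Q_n(\pi)+o(1)$. Passing from
$(F,q)$ to $(F^q,q^*)$ does not change the graph that remains when the $m$ edges
are deleted. It only exchanges the labels $2$ and $3$. Thus $\varphi^*$ is the
function associated in the same way with the matching $\pi'$ obtained from $\pi$
by this exchange. Proposition \ref{prop:rev}, the bound
$\P(\cA_L^c)\le1/L+n^{-20}$ and \eqref{eq:QP} give
\[
\limsup_{n\to\infty}|\P(\Pi_m=\pi)-\P(\Pi_m=\pi')|\le\frac{36}L+2\eta_L(x)\,.
\]
The left-hand side depends on neither $x$ nor $L$. Letting $x\downarrow0$ and
then $L\to\infty$ shows that it vanishes.

Hence every subsequential limit of the law of $\Pi_m$ is invariant under the
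transposition $(2\ 3)$ of labels. It is also invariant under reversing and
permuting the arrows. These operations generate all permutations of the $2m$
labels, which act transitively on matchings. So the limit is uniform.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}\label{sec:count}

Most cycles contain a vanishing fraction of the edges, so Proposition
\ref{prop:equi} does not apply to them directly. We transfer it to these cycles
by merging. For a cycle $\gamma$ of length $|\gamma|$, let $X_\gamma$ be the
proportion of its edges that are strong.

\begin{proposition}\label{prop:cycles}
For fixed $L\ge L_0$,
\[
\lim_{k_0\to\infty}\limsup_{n\to\infty}\,\sup_{k_0\le k\le n/2}
k\,\E\sum_{\gamma:\,|\gamma|=k}|X_\gamma-X|=0\,.
\]
\end{proposition}

\begin{proof}
Let $H(F,e,\xi):=|X_k(e)-X|$, and let $q\in\cQ_k(F_n)$ have its first arrow on
$\gamma$. The $k$ arrows following $\tilde e$ in $F_n^q$ run through the edges
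of $\gamma$, with $aa'$ in place of $ab$. Hence
\[
|X_\gamma-X|\le H(F_n^q,\tilde e,\Theta\xi)+2\Delta_q/k\,.
\]
For each $\gamma$ at least $2k(n-k)\ge kn$ of these switches are admissible or
obstructed. We sum the displayed bound over the admissible ones and the bound
$|X_\gamma-X|\le1$ over the obstructed ones. By Lemma \ref{lem:merge}(a),(b) and
\eqref{eq:Delta},
\begin{align*}
kn\,\E\sum_{|\gamma|=k}|X_\gamma-X|
&\le C_R\,n\,\big(\E|X_k(e)-X|\big)^{1/2}\\
&\qquad+\Big(\eps_R+\frac{16(1+L)}k\Big)\E|\cQ_k(F_n)|+4n^{-18},
\end{align*}
where $e$ is a uniform arrow. By \eqref{eq:Qk} and Lemma \ref{lem:merge}(c), we
have $\E|\cQ_k(F_n)|\le Cn$. Divide by $n$, use \eqref{eq:lln}, and let
$R\to\infty$ last.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The upper bound in \eqref{eq:Nk} is Lemma \ref{lem:merge}(c). For the lower
bound, let $e$ be a uniform arrow and $\gamma(e)$ its cycle. By Theorem
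\ref{thm:PD}, the probability that $|\gamma(e)|\ge n/2+3$ converges to
$\P(\mathrm{Beta}(1,\frac12)>\frac12)=2^{-1/2}$. On this event, inverting
\eqref{eq:bij} gives a switch at the edges of $e$ and $e+k$ that splits off a
$k$-cycle. Fix $R$ with $\eps_R\le\frac1{10}$. With probability at least
$\frac12$, this switch is defined and $R$-safe and both its edges have level at
most $R$. Summing \eqref{eq:dom}, with $M=R$ and $H=1$, over all these switches
gives
\[
n\le R^2e^{5R}\,\E|\cQ_k(F_n)|\le4R^2e^{5R}\,kn\,\E N_k\,.
\]

We turn to the total number of cycles. Put $\lambda:=\frac12\log n$ and let
$\phi\ge0$ be a Lipschitz function of compact support on $[0,\infty)$. Fix
$L\ge L_0$, $x>0$ and $k_0\ge3$, and let $I$ be the set of integers in
$[k_0,n/k_0]$. Define
\[
\varphi(F,S,q):=\frac{\one\{X\ge x\}\,\phi(N(F)/\lambda)}{4nkX^2}
\qquad\text{if }q\in\cQ_k(F)\text{ with }k\in I,
\]
and $\varphi:=0$ otherwise. Counting pairs of strong arrows, and using the
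bijection \eqref{eq:bij} for $\varphi^*$, we find
\[
\Sigma\varphi=\one\{X\ge x\}\,\phi\Big(\frac N\lambda\Big)A,\qquad
\Sigma\varphi^*=\one\{X\ge x\}\,\phi\Big(\frac{N+1}\lambda\Big)B,
\]
where
\begin{gather*}
A:=\frac1{X^2}\sum_{\gamma:\,|\gamma|\in I}
X_\gamma\Big(X-\frac{|\gamma|}nX_\gamma\Big),\\
B:=\frac1{2nX^2}\sum_es(e)Y(e),\qquad
Y(e):=\sum_{k\in I,\ k+3\le|\gamma(e)|}\frac{s(e+k)}{2k}\,.
\end{gather*}
We claim that
\begin{equation}\label{eq:AB}
\lim_{k_0\to\infty}\limsup_{n\to\infty}\frac1\lambda\,
\E\big[|A-N|+|B-\lambda|\,;\,X\ge x\big]=0\,.
\end{equation}

On $\{X\ge x\}$, the contribution of a cycle $\gamma$ to $A$ differs from one by
at most $x^{-2}(|X_\gamma-X|+1/k_0)$. The expected number of cycles with length
outside $I$ is $O(\log k_0)$. So the part of \eqref{eq:AB} concerning $A$
follows from Proposition \ref{prop:cycles} and the upper bound in \eqref{eq:Nk}.

For $B$, the identity $s(e+k)=kX_k(e)-(k-1)X_{k-1}(e)$ gives
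\[
\sum_{k\in I}\frac{s(e+k)}{2k}=\sum_{k\in I}\frac{X_{k-1}(e)}{2k}+O(1)\,.
\]
Also $\sum_{k\in I}1/(2k)=\lambda+O(\log k_0)$, and a uniform arrow satisfies
$\P(|\gamma(e)|<n/k_0+3)\le C/k_0$ by \eqref{eq:Nk}. Therefore
\[
\E|Y(e)-\lambda X|\le
\lambda\Big(\sup_{k\ge k_0-1}\E|X_k(e)-X|+\frac C{k_0}\Big)+O(\log k_0)\,.
\]
Since $B-\lambda=(2nX^2)^{-1}\sum_es(e)(Y(e)-\lambda X)$, the rest of
\eqref{eq:AB} follows from \eqref{eq:lln}.

Now apply Proposition \ref{prop:rev} and divide by $\lambda$. By \eqref{eq:AB}
we may replace $A$ by $N$ and $B$ by $\lambda$ on both sides, with an error that
vanishes as $n\to\infty$ and then $k_0\to\infty$. Both $\phi(y)$ and $y\phi(y)$
are bounded, and $\phi$ is Lipschitz, so
\[
\limsup_{n\to\infty}\Big|\E\Big[\Big(\frac N\lambda-1\Big)
\phi\Big(\frac N\lambda\Big)\Big]\Big|\le C_\phi\Big(\frac1L+\eta_L(x)\Big)\,.
\]
Letting $x\downarrow0$ and then $L\to\infty$ shows that the left-hand side is
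zero. By Lemma \ref{lem:merge}(c), $N/\lambda$ is bounded in $L^2$. Each of its
subsequential limit laws integrates $(y-1)\phi(y)$ to zero for all $\phi$ as
above, and is therefore the point mass at $1$. Hence $N/\lambda\to1$ in
probability, and the $L^2$ bound gives convergence in $L^1$.
\end{proof}

\section{Consequences and conclusion}\label{sec:concl}

Theorem \ref{thm:PD} gives explicit answers to questions about the subtours of
the relaxation. By exchangeability of the vertices and \eqref{eq:ewens} with
$m=2$, two given vertices lie on the same cycle of $F_n$ with probability
tending to $\frac23$. The probability that a single cycle contains more than
half of the vertices tends to
\[
\int_{1/2}^1\frac{dy}{2y\sqrt{1-y}}=\log(1+\sqrt2)\approx0.881\,.
\]
For every $\eps>0$, a number of cycles depending only on $\eps$ covers all but
$\eps n$ vertices with probability at least $1-\eps$, for large $n$.

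Proposition \ref{prop:equi} comes with no useful rate, so our argument does not
give the fluctuations of $N$. We expect them to be Gaussian with variance
asymptotic to $\frac12\log n$, as for a uniform 2-factor. We have also not
determined the limit of $\E N_k$ for fixed $k$, which may depend on the cost
distribution.

\appendix
\section{A priori estimates}\label{sec:app}

Here we prove Proposition \ref{prop:apriori}. We begin with the levels of the
optimal edges.

\begin{lemma}\label{lem:levels}
For suitable constants in $\psi$, the property in Proposition
\ref{prop:apriori}(i) holds with probability at least $1-n^{-70}$.
\end{lemma}

\begin{proof}
Orient all edges of the complete graph by independent fair coins. For
$1\le s\le s_0:=\lfloor n/40\rfloor$ put $r_s:=1000\log(n/s)$. Given a set $A$
of $s$ vertices, each vertex outside $A$ independently fails to receive an arc
of level at most $r_s$ from $A$, with probability at most $\exp(-sr_s/(2n))$.
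Since $n-31s\ge9n/40$, the probability that for some $A$ fewer than $30s$
vertices receive such an arc is at most
\[
\binom ns\binom n{30s}e^{-9sr_s/80}\le(n/s)^{(2+30-112)s}\le n^{-80}\,.
\]
The same holds for arcs into $A$. We work on the event that none of these
exceptions occurs, which has probability at least $1-n^{-70}$.

Orient each cycle of $F_n$ and let $v^+$ be the successor of $v$. Consider the
digraph formed by the arcs $(v,v^+)$ and the randomly oriented outer edges. Each
edge appears in exactly one direction, so every cycle cover of this digraph is a
2-factor. Thus $v\mapsto v^+$ is an optimal assignment in it. By linear
programming duality there are numbers $\alpha_u,\beta_v$ with
$\alpha_u+\beta_v\le h(\xi_{uv})$ for all its arcs $(u,v)$, and with equality
when $v=u^+$. In particular $\alpha_u+\beta_{u^+}\ge0$. Write $\alpha_{(s)}$ and
$\beta_{(s)}$ for the $s$-th largest values.

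Let $A$ consist of $s\le s_0$ vertices with the largest values of $\alpha$. It
has at most $2s$ neighbours in $F_n$, so at least $28s$ vertices $v$ receive an
outer arc of level at most $r_s$ from $A$. These satisfy
$\beta_v\le h(r_s)-\alpha_{(s)}$, and their predecessors $u$ satisfy
$\alpha_u\ge\alpha_{(s)}-h(r_s)$. Together with the symmetric argument this
gives
\begin{equation}\label{eq:spread}
\alpha_{(s)}\le\alpha_{(28s)}+h(r_s),\qquad
\beta_{(s)}\le\beta_{(28s)}+h(r_s)\,.
\end{equation}
Since $28s_0>n/2$, some vertex $v$ satisfies both
$\beta_v\le h(r_{s_0})-\alpha_{(s_0)}$ and
$\beta_v\ge\beta_{(s_0)}-h(r_{s_0})$. Hence
$\alpha_{(s_0)}+\beta_{(s_0)}\le2h(r_{s_0})$. At most $\log(n/s)$ iterations of
\eqref{eq:spread} lead from $s$ to an index of at least $s_0$, so
\[
\alpha_{(s)}+\beta_{(s)}\le4\log(n/s)\,h(r_s)\le C\big(\log(n/s)\big)^{1+1/d}\,.
\]
All but at most $2(s-1)$ edges of $F_n$ have cost at most
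$\alpha_{(s)}+\beta_{(s)}$, and so by \eqref{eq:h} have level at most
$x_s:=C(\log(n/s))^{d+1}$.

For $x>x_{s_0}$, take the least $s$ with $x_s<x$. Then at most
$2(s-1)\le2n\exp(-(x/C)^{1/(d+1)})$ edges of $F_n$ have level at least $x$. The
remaining range of $x$ is bounded and is covered by enlarging the constant in
$\psi$.
\end{proof}

\begin{lemma}\label{lem:gains}
For a suitable constant in $W_n$, the property in Proposition
\ref{prop:apriori}(ii) holds with probability at least $1-n^{-60}$.
\end{lemma}

\begin{proof}
Put $y_n:=(\log n)^{d+2}$, so that $n\psi(y_n)<1$. By Lemma \ref{lem:levels},
all edges of $F_n$ have level below $y_n$ with probability at least
$1-n^{-70}$.

For an edge $f=uv$, let $E_f$ be the event that $g^{\{f\}}_{uv}>h(y_n+1)$
relative to the cheapest 2-factor avoiding $f$. This event is independent of
$\xi_f$. If it occurs and $y_n\le\xi_f\le y_n+1$, then that 2-factor has an
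alternating circuit of positive gain, and so $f\in F_n$. Hence
$\P(E_f)\le n\cdot n^{-70}$. With probability at least $1-n^{-60}$, therefore,
all edges of $F_n$ have cost at most $h(y_n+1)$, and
$g^{\{uv\}}_{uv}\le h(y_n+1)$ for all outer edges $uv$ of $F_n$.

On this event consider any alternating trail. Dropping outer edges at its ends
does not decrease its gain, so we may assume that it begins and ends with an
inner edge. Let $u$ be its starting point and $v_1,\dots,v_r$ the terminal
vertices of its successive inner edges. Each vertex occurs at most twice in this
list. The trail contains at most two outer edges at $u$, since each of them is
preceded or followed at $u$ by its own inner edge. So for all but at most ten
indices $j$, the pair $uv_j$ is an outer edge that is not on the trail.

Cut the trail after the last such $v_j$, or discard it if there is none. This
removes at most ten inner edges, and what remains has gain at most $h(y_n+1)$.
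The original gain is thus at most $11h(y_n+1)\le C(\log n)^{1+2/d}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Let $\cG$ be the event that the properties in (i) and (ii) hold, that at most
$n^{3/2}$ edges have level at most $\sqrt n$, and that for every integer
$0\le x\le n^{1/10}$ at least $n/2-n^{2/3}$ edges have level in $[x,x+1)$. The
two lemmas and Chernoff's bound give $\P(\cG^c)\le n^{-40}$. It remains to prove
(iii).

Let $F$ be typical and let $f=uv$ be an outer edge. Under $\P_F$, given the
other levels, the only constraint on $\xi_f$ is $h(\xi_f)\ge g^{\{f\}}_{uv}$.
Thus $\xi_f$ is conditionally uniform on $(t_f,n)$, where
$t_f:=\inf\{x:h(x)\ge g^{\{f\}}_{uv}\}$. For integers $0\le x\le n^{1/10}$ it
follows that
\[
\P_F(x\le\xi_f<x+1)\le\frac{\P_F(t_f<x+1)}{n-x-1}\,.
\]
As $F$ is typical, the sum of the left-hand sides over all outer edges is at
least $n/2-n^{2/3}-n\psi(x)-1$. There are fewer than $n^2/2$ outer edges, so
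\begin{equation}\label{eq:thresh}
\sum_{f\notin F}\P_F(t_f\ge x+1)\le n^2\psi(x)+2n^{5/3}\,.
\end{equation}

On $\cG\cap U_F$ every $\zeta_{uv}$ is at most $Z_n:=\kappa(1+W_n)^d$, which is
polylogarithmic in $n$. On this event, all but $O(n^{3/2})$ pairs $(u,v)$ form
an outer edge $f$ of level above $\sqrt n$. A trail through such an edge has
gain at most $2W_n-h(\sqrt n)<0$, so $g_{uv}=g^{\{f\}}_{uv}$. By \eqref{eq:h} we
have $t_f\le CW_n^d$, and then $g_{uv}\le h(t_f+1)\le C(t_f+1)^{1/d}$. Hence
$\zeta_{uv}\le C(t_f+1)$ for these pairs. If $L_0$ is large, \eqref{eq:thresh}
now gives
\[
\frac1{n^2}\,\E_F\big[\#\{(u,v):\zeta_{uv}\ge y\};\cG\big]
\le2\psi(cy)+Cn^{-1/3}\qquad(L_0\le y\le Z_n)\,.
\]
Integrating this tail bound, we obtain for $L\ge L_0$
\[
\E_F[T_L;\cG]\le2L^2\psi(cL)+4\int_L^\infty y\,\psi(cy)\,dy+Cn^{-1/3}Z_n^2\,.
\]
After increasing $L_0$, the right-hand side is at most $1/(2L^2)$ for large $n$.
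By Markov's inequality, $\P_F(\cA_L^c)\le n^{-20}+1/(2L)\le1/L$.
\end{proof}

\end{document}
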